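\documentclass[12pt]{amsart}
\usepackage[shortlabels]{enumitem}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black,urlcolor=black]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\vol}{vol}

\begin{document}
\title[Lyapunov spectrum of forced flows]{The Lyapunov spectrum of randomly forced incompressible flows at small diffusivity: a half-plane approach}
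\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the small Lyapunov exponents of the transfer operator cocycle of an incompressible flow with diffusivity $\kappa$, for any spatially Lipschitz velocity field and any ergodic forcing. As $\kappa\to0$ outside a set of finite logarithmic measure, $\lambda_k^\kappa/\kappa\to-\mu_k$ for every $k$, where the $\mu_k$ are the eigenvalues of an infinite-time dynamic Laplacian, and the Oseledets spaces converge to its eigenspaces. An example shows that the exceptional set cannot be omitted. The method also gives lower bounds in the absence of coherent structures. For flows of finite mean energy, all exponents are finite for almost every $\kappa$, and $\lambda_2^\kappa\ge-C/\kappa$ for most small $\kappa$. For a given bounded velocity field and initial datum, super-exponential decay can occur only for a null set of diffusivities.
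\end{abstract}

\maketitle

\section{Introduction}
A forced system is metastable when some features of an initial distribution survive for much longer than it takes the dynamics to stir them. Ocean gyres and eddies are the standard examples. For a single map, such features correspond to eigenvalues of the transfer operator close to one \cite{KL}. Under stationary forcing, Froyland, Lloyd and Quas \cite{FLQ} proposed to describe them by Lyapunov exponents of the transfer operator cocycle close to zero. The associated Oseledets spaces are then the \emph{coherent structures} of the system.

The hard part of this programme is to prove that such exponents exist. Subadditivity gives upper bounds, but lower bounds can be destroyed by arbitrarily small perturbations \cite{GTQcollapse}. Building on work of Horan \cite{Horan}, Gonz\'alez-Tokman and Quas \cite{GTQ} computed the second exponent of random paired tent maps to first order in the leakage, and found that it equals minus the mean leakage rate. Gonz\'alez-Tokman and Peters \cite{GTP1,GTP2} then treated coherent structures and jump processes for wider classes of metastable interval maps. These results, like the stability theorem of Crimmins \cite{Crimmins}, start from an unperturbed system whose slow modes are uniformly separated from all others.

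The systems which motivated the theory have no such separation. They are incompressible flows with a small diffusivity $\ka$ (see, for instance, \cite{FK}), and at $\ka=0$ their transfer operators are unitary on $L^2$. For these flows there is a second, geometric, theory of coherent structures, based on Froyland's \emph{dynamic Laplacian} \cite{Froyland,KK}. It describes the limit $\ka\to0$ on a fixed time interval. Lyapunov exponents require the limits to be taken in the opposite order. For steady flows, the limit of the spectral gap divided by $\ka$ was found by Franke, Hwang, Pai and Sheu \cite{FHPS}, following the results of \cite{BHN,CKRZ} on the role of $H^1$ first integrals and eigenfunctions. The criterion of \cite{CKRZ} was extended to time-periodic flows in \cite{KSZ}. We know of no corresponding lower bound under general aperiodic forcing.

In this work we show that the two theories agree, for every ergodic forcing and with no assumption on the Lagrangian dynamics. We construct the dynamic Laplacian over an infinite time interval, and prove that its eigenvalues give all Lyapunov exponents to first order in $\ka$, and that its eigenspaces are the limits of the Oseledets spaces. The convergence holds outside a set of diffusivities of finite logarithmic measure. We show by an example that some exceptional set is necessary.

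Our method also bears on the opposite question, of how fast a stirred scalar can decay. The general lower bounds on its $L^2$ norm are doubly exponential in time \cite{Poon,MD}. Miles and Doering \cite{MD} predicted exponential decay, at a rate of order at most $1/\ka$ when the speed of the flow is constrained. Rowan \cite{Rowan} constructed bounded flows for which, at a prescribed diffusivity, a solution decays super-exponentially. On the other hand, Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} bounded the rate by a negative power of $\ka$ for two-dimensional Navier--Stokes flows with non-degenerate noise. We prove the bound $C/\ka$ for all ergodic flows of finite energy, outside a set of diffusivities of small logarithmic measure. A version for individual solutions holds without stationarity.

The main idea is to let the diffusivity be complex. The solution operator is a contraction whenever $\re\ka>0$, so each of its matrix coefficients is a bounded holomorphic function on a half-plane. Such a function cannot be much smaller than its behaviour at a boundary point suggests, except near its zeros, and the zeros affect only a small part of the real axis. The resulting estimate is uniform in time, and this is what allows the two limits to be exchanged.

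Complex analysis has been used to bound Lyapunov exponents from below since Herman \cite{Herman}. Lemm and Sutter \cite{LS} obtained bounds for averages over complex powers of the matrices in a product, and analyticity in the diffusivity underlies the bounds of Avellaneda and Majda \cite{AM} on effective diffusivities. Our Lemma~\ref{lem:half} is a quantitative form of a phenomenon found by Ahlfors and Heins \cite{AH} and Hayman \cite{Hayman}.

\section{Notation and main results}
Let $X$ be a compact connected Riemannian manifold, with smooth and possibly empty boundary. We write $\|\cdot\|$ for $L^2$ norms and for the associated operator norms. Let $A=-\Delta$, with Neumann boundary conditions. Its eigenvalues are $0=\nu_1<\nu_2\le\cdots$, with real orthonormal eigenfunctions $\varphi_j$, and we set $\bar\nu_k=\nu_1+\dots+\nu_k$.

Let $(\sigma^t)$ be a measurable, ergodic, measure-preserving flow on a Lebesgue probability space $(\Omega,\PP)$. Let $u_\om(x)$ be a jointly measurable family of divergence-free vector fields, tangent to $\partial X$. We assume that, for almost every $\om$, the function $t\mapsto\|u_{\sigma^t\om}\|_{W^{1,\infty}}$ is locally bounded. No integrability in $\om$ is required. The \emph{transfer operator cocycle} $\LL_\om^{\ka(t)}$ is the solution operator on $L^2(X)$ of
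\begin{equation}\label{eq:AD}
\partial_t\theta+u_{\sigma^t\om}\cdot\nabla\theta=\ka\Delta\theta .
\end{equation}
For $\ka,t>0$ it is a compact contraction. For $\ka=0$ it is the unitary operator $U_\om^{(t)}f=f\circ(\Phi^t_\om)^{-1}$, where $\Phi_\om^t$ is the bi-Lipschitz flow map.

By Kingman's theorem, for each $\ka>0$ and almost every $\om$,
\begin{equation}\label{eq:kingman}
\begin{split}
\Lambda_k^\ka&:=-\lim_{T\to\infty}\tfrac1T\log\big\|{\textstyle\bigwedge^k}\LL_\om^{\ka(T)}\big\|\\
&\phantom{:}=\sup_{T>0}\Big(-\tfrac1T\,\EE\log\big\|{\textstyle\bigwedge^k}\LL_\om^{\ka(T)}\big\|\Big)\in[0,\infty].
\end{split}
\end{equation}
The Lyapunov exponents $0=\lam_1^\ka>\lam_2^\ka\ge\cdots\ge-\infty$ are defined by $\lam_1^\ka+\dots+\lam_k^\ka=-\Lambda_k^\ka$, with $\lam_k^\ka=-\infty$ when $\Lambda_k^\ka=\infty$. If $\lam_k^\ka>\lam_{k+1}^\ka$, there is an Oseledets splitting $L^2=V_k^\ka(\om)\oplus W_k^\ka(\om)$, where $V_k^\ka$ carries the first $k$ exponents (see \S\ref{s:spaces}). We denote by $\Pi_k^\ka(\om)$ the projection onto $V_k^\ka(\om)$ along $W_k^\ka(\om)$.

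The dynamic Laplacian on $[0,T]$ is $-A_{\om,T}$, where $A_{\om,T}$ is the operator of the quadratic form
$$
f\mapsto\frac1T\int_0^T\|\nabla U_\om^{(t)}f\|^2\,dt,\qquad f\in H^1(X).
$$
Let $\mu_1(\om,T)\le\mu_2(\om,T)\le\cdots$ be the eigenvalues of $A_{\om,T}$. A measurable family $V(\om)$ of $k$-dimensional subspaces of $L^2$ is called \emph{material} if $U_\om^{(t)}V(\om)=V(\sigma^t\om)$ almost surely, for each $t$. Its \emph{energy} is $\EE\sum_{i}\|\nabla e_i\|^2\in[0,\infty]$, where $(e_i)$ is an orthonormal basis of $V(\om)$.

\begin{prop}\label{prop:dynlap}
There are constants $0=\mu_1<\mu_2\le\mu_3\le\cdots\le\infty$, with $\mu_k\to\infty$, such that $\mu_k(\om,T)\to\mu_k$ almost surely as $T\to\infty$. Every material family of dimension $k$ has energy at least $\bar\mu_k:=\mu_1+\dots+\mu_k$.

If $\mu_k<\mu_{k+1}$, then the orthogonal projection onto the first $k$ eigenfunctions of $A_{\om,T}$ converges in norm, almost surely, to a projection $P_k(\om)$. Its range is a material family of energy $\bar\mu_k$.
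\end{prop}

The \emph{logarithmic measure} of $E\subset(0,\infty)$ is $|E|_{\log}=\int_Ed\ka/\ka$. Throughout the paper,
$$
m(s)=\frac{C_0}{e^{(s-1)/2}-1},\qquad s>1,
$$
where $C_0$ is the absolute constant defined in \eqref{eq:C0}. Our main result is the following.

\begin{thm}\label{mainthm}
There is a set $E\subset(0,1)$ with $|E|_{\log}<\infty$ such that, as $\ka\to0$ outside $E$,
\begin{enumerate}[(a)]
\item $\lam_k^\ka/\ka\to-\mu_k$ for every $k$;
\item whenever $\mu_k<\mu_{k+1}$, $\|\Pi_k^\ka(\om)-P_k(\om)\|\to0$ in probability.
\end{enumerate}
Furthermore, for every $k$ and $s>1$,
\begin{gather}
\liminf_{\ka\to0}\Lambda_k^\ka/\ka\ge\bar\mu_k,\label{eq:upper}\\
\big|\{\ka>0:\Lambda_k^\ka>s\ka\bar\mu_k\}\big|_{\log}\le m(s).\label{eq:lower}
\end{gather}
\end{thm}

In particular, $\limsup_{\ka\to0}\lam_2^\ka/\ka=-\mu_2$. Thus $\lam_2^\ka/\ka\to-\infty$ if and only if there is no material family of finite energy and dimension at least two. This is the analogue, for arbitrary ergodic forcing, of the criteria of \cite{CKRZ,FHPS,KSZ}.

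\begin{thm}\label{thm:example}
There is a shear flow on a flat two-torus, with ergodic forcing and bounded derivatives of all orders in space and time, for which $\mu_2<\infty$ and $\liminf_{\ka\to0}\lam_2^\ka/\ka<-\mu_2$.
\end{thm}

The next two results give lower bounds which remain useful when $\mu_2=\infty$.

\begin{thm}\label{thm:energy}
Suppose that $\mathcal K=\EE\|u_\om\|^2$ is finite and that $\nu_k<\nu_{k+1}$. There is a constant $C_k$, depending only on $X$ and $k$, such that for every $s>1$,
$$
\ka\bar\nu_k\le\Lambda_k^\ka\le\ka\bar\nu_k+sC_k\mathcal K/\ka
$$
for all $\ka>0$ outside a set of logarithmic measure at most $m(s)$. In particular, for almost every $\ka$ all Lyapunov exponents are finite. Also, with $C$ depending only on $X$,
$$
\ka\nu_2\le-\lam_2^\ka\le\ka\nu_2+sC\mathcal K/\ka
$$
outside a set of logarithmic measure at most $m(s)$.
\end{thm}

\begin{thm}\label{thm:individual}
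Let $u\in L^\infty([0,\infty)\times X)$ be any divergence-free field tangent to $\partial X$. Let $\theta^\ka$ solve $\partial_t\theta+u\cdot\nabla\theta=\ka\Delta\theta$ with a fixed real initial datum $\theta_0$ of norm one. There is a constant $K=K(X,\theta_0,\|u\|_\infty)$ such that, for all $t\ge1$ and $s>1$,
\begin{equation}\label{eq:individual}
\big|\{\ka\in(0,1):\|\theta^\ka(t)\|<e^{-sKt/\ka}\}\big|_{\log}\le m(s).
\end{equation}
Consequently, for almost every $\ka\in(0,1)$,
$$
\limsup_{t\to\infty}\tfrac1t\log\|\theta^\ka(t)\|>-\infty,
$$
and $\|\theta^\ka(t)\|\ge\exp(-C_\ka\,t\log\log t)$ for all large $t$.
\end{thm}

\begin{rmk}
Theorem~\ref{mainthm} concerns exponents of order $\ka$. When $\mu_k=\infty$, it does not identify the order of $\lam_k^\ka$. Theorems~\ref{thm:energy} and~\ref{thm:individual} do not give the $\ka$-independent bound on the decay rate which \cite{MD} predicts for flows with bounded gradient.
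\end{rmk}

\subsection{Connection with averaged leakage}
For the paired tent maps of \cite{GTQ}, the sign function is invariant when the leakage parameter $\ep$ is zero, and $\lam_2^\ep$ is, to first order, minus the mean rate at which the leakage erodes it. Theorem~\ref{mainthm} has the same form, although it does not contain that result. Suppose that $f_\om$ has mean zero and norm one, and is transported by the flow. For instance, it may be built from the nested material curves of a moving vortex. Then $1$ and $f_\om$ span a material family, so \eqref{eq:lower} gives
$$
\lam_2^\ka\ge-s\ka\,\EE\|\nabla f_\om\|^2
$$
outside a set of logarithmic measure $m(s)$. Nothing needs to be known about the flow away from the vortex.

Conversely, suppose that $\mu_2<\mu_3$. Then the range of $P_2(\om)$ is spanned by $1$ and a function $f_\om$ of mean zero and norm one, with $f_{\sigma^t\om}\circ\Phi_\om^t=\pm f_\om$. By Theorem~\ref{mainthm}(b), the second Oseledets function converges to $\pm f_\om$. The pair of sets $\{f_\om>0\}$, $\{f_\om<0\}$ is carried exactly by the flow, as the Dellnitz--Froyland Ansatz suggests.

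\section{Proof of the main theorem}
We first prove the half-plane inequality and construct the limit of the dynamic Laplacians. We then bound the exponents from below and from above, and finally treat the Oseledets spaces.

\subsection{An inequality in the half-plane}
For $t>0$, let
$$
g(t)=\frac{2t}{1+t^2},\qquad h(t)=\frac{\artanh g(t)}{g(t)}\ge1 .
$$
We have $h(t)=\log(1/|t-1|)+O(1)$ near $t=1$, and $h(t)-1=O(g(t)^2)$ near $0$ and $\infty$. Hence
\begin{equation}\label{eq:C0}
C_0:=\int_0^\infty\big(e^{(h(t)-1)/2}-1\big)\frac{dt}t<\infty .
\end{equation}

\begin{lem}\label{lem:half}
Let $F$ be a holomorphic map from $\{\re z>0\}$ to the closed unit ball of a Hilbert space, and let $v=-\log\|F\|$. Let $s>1$, $a\ge0$ and $y>0$.
\begin{enumerate}[(a)]
\item If $v(y)\le ay$, then $|\{x>y:v(x)>sax\}|_{\log}\le m(s)$.

If $\limsup_{x\to0}v(x)/x\le a$, the same holds with $y=0$.
\item If $v(y)\le a/y$, then $|\{0<x<y:v(x)>sa/x\}|_{\log}\le m(s)$.

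If $\limsup_{x\to\infty}xv(x)\le a$, the same holds with $y=\infty$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (b) follows from (a), applied to $F(1/z)$. The sets in (a) increase as $a$ or $y$ decreases, so it suffices to prove the first statement of (a), for $a>0$.

Replace $F$ by its component in the direction of $F(y)$. This leaves $v(y)$ unchanged and can only increase $v$ elsewhere, so we may assume that $F$ is scalar. Let $w_n$ be its zeros, repeated by multiplicity. The Blaschke factorization gives
$$
v(x)=H(x)+\sum_nG(x,w_n),\qquad G(x,w)=\log\Big|\frac{x+\bar w}{x-w}\Big|,
$$
where $H\ge0$ is harmonic. For $x\ge y$, Harnack's inequality gives $H(x)/x\le H(y)/y$.

Write $r=|w|$ and $c=\re w/r\in(0,1]$. Then $G(x,w)=\artanh(c\,g(x/r))$. Since $\artanh$ is convex on $[0,1)$,
$$
c\,g(x/r)\le G(x,w)\le c\,g(x/r)\,h(x/r).
$$
The function $g(x/r)/x=2r/(x^2+r^2)$ decreases in $x$. Hence, for $x\ge y$,
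$$
\frac{G(x,w)}x\le h(x/r)\,\frac{G(y,w)}y .
$$
Put $p_n=G(y,w_n)/(ay)$. Since $v(y)\le ay$, we have $\sum p_n\le1$ and
$$
\frac{v(x)}{ax}-1\le\sum_np_n\big(h(x/|w_n|)-1\big).
$$
The function $\Psi(\tau)=e^{\tau/2}-1$ is convex and increasing, with $\Psi(0)=0$. At any $x>y$ with $v(x)>sax$, we therefore have
$$
\Psi(s-1)\le\sum_np_n\Psi\big(h(x/|w_n|)-1\big).
$$
The integral of the right side against $dx/x$ is at most $C_0$. The lemma follows from Markov's inequality.
\end{proof}

\subsection{Complex diffusivities}\label{s:complex}
This subsection uses only that $u$ is bounded on $[0,T]\times X$. For $\re z>0$, Lions' theorem \cite[Chapter 3]{LM} states that
$$
\theta\mapsto(\partial_t\theta+u\cdot\nabla\theta+zA\theta,\ \theta(0))
$$
is an isomorphism from $L^2(0,T;H^1)\cap H^1(0,T;(H^1)^*)$ onto the product $L^2(0,T;(H^1)^*)\times L^2$. This map is affine in $z$, so the solution operator $\LL_\om^{z(T)}$ is holomorphic in $z$.

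We identify $\bigwedge^kL^2(X)$ with the antisymmetric functions on $X^k$. For $\Theta$ in this space, $\Theta^z(t)=\bigwedge^k\LL_\om^{z(t)}\Theta$ solves
$$
\partial_t\Theta^z+B\Theta^z=z\Delta\Theta^z,\qquad B=\sum_{i=1}^ku_{\sigma^t\om}(x_i)\cdot\nabla_{x_i}.
$$
The operator $B$ is skew-symmetric, and the lowest eigenvalue of $-\Delta$ on antisymmetric functions is $\bar\nu_k$. Hence
\begin{equation}\label{eq:energy}
\tfrac{d}{dt}\|\Theta^z\|^2=-2\re z\,\|\nabla\Theta^z\|^2\le-2\bar\nu_k\re z\,\|\Theta^z\|^2 .
\end{equation}
If $\|\Theta\|=1$, Lemma~\ref{lem:half} thus applies both to $z\mapsto\Theta^z(T)$ and to $z\mapsto e^{z\bar\nu_kT}\Theta^z(T)$. For real diffusivities we work with real functions.

Let $P$ be the orthogonal projection onto a subspace $V$ with orthonormal basis $e_1,\dots,e_k$. For a non-negative operator or form $Q$, we write $\tr(QP)=\sum_i\langle Qe_i,e_i\rangle\in[0,\infty]$. If $\Theta$ is the unit vector $e_1\wedge\dots\wedge e_k$, then $\|\nabla\Theta\|^2=\tr(AP)$, and $\|\Theta^\ka(T)\|$ is the factor $\vol(\LL_\om^{\ka(T)}|V)$ by which volumes in $V$ are multiplied. The norm in \eqref{eq:kingman} is the supremum of this factor over $V$.

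\subsection{Construction of the limiting operator}\label{s:limit}
Here we prove Proposition~\ref{prop:dynlap}. For $R\in\mathbb N$, let $A^R=\min(A,R)$, so that $R-A^R$ has finite rank. Set
$$
A^R_{\om,T}=\frac1T\int_0^T(U_\om^{(t)})^*A^RU_\om^{(t)}\,dt\le A_{\om,T}.
$$
The formula $Y\mapsto(U_\om^{(t)})^*Y(\sigma^t\om)U_\om^{(t)}$ defines a unitary group on the square-integrable functions from $\Omega$ to the Hilbert--Schmidt operators. By von Neumann's theorem and the scalar maximal inequality, its ergodic averages converge in mean and almost surely, and the limits for $T\to\infty$ and $T\to-\infty$ are the same (compare \cite{BS}). We apply this to $R-A^R$. It follows that
\begin{equation}\label{eq:AR}
\|A^R_{\om,T}-\bar A^R_\om\|\to0\quad\text{almost surely and in mean},
\end{equation}
where $0\le\bar A^R_\om\le R$, the operator $R-\bar A^R_\om$ is compact, and
$$
\bar A^R_{\sigma^t\om}=U_\om^{(t)}\bar A^R_\om(U_\om^{(t)})^* .
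$$
By ergodicity, the min-max values $\mu_1^R\le\mu_2^R\le\cdots$ of $\bar A^R_\om$ are non-random. We write $\bar\mu_k^R$ for the sum of the first $k$.

The operators $\bar A_\om^R$ increase with $R$. By the monotone convergence theorem for forms \cite{Simon}, the form $\sup_R\langle\bar A^R_\om f,f\rangle$ defines a self-adjoint operator $\bar A_\om$ on the closure of the subspace where it is finite. Moreover, $(1+\bar A^R_\om)^{-1}$ decreases strongly to $(1+\bar A_\om)^{-1}$, extended by zero.

This convergence holds in norm. Indeed, for $R\ge R_0$, the difference of the two resolvents is non-negative and bounded above by $(1+R_0)^{-1}$ plus a fixed compact operator. Testing it on weakly convergent unit vectors shows that the upper limit of its norm is at most $(1+R_0)^{-1}$. Thus $\bar A_\om$ has compact resolvent, and the numbers $\mu_k:=\lim_R\mu_k^R$ are its eigenvalues, followed by $\infty$ if there are only finitely many. In particular, $\mu_k\to\infty$.

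Let $P(\om)$ project onto a material family of dimension $k$. Then $\tr(A^R_{\om,T}P(\om))$ is the time average of $\tr(A^RP(\sigma^t\om))$. Taking expectations, and letting $T\to\infty$ and then $R\to\infty$, we obtain
\begin{equation}\label{eq:trace}
\EE\tr(AP(\om))=\EE\tr(\bar A_\om P(\om))\ge\bar\mu_k,
\end{equation}
where the last step is Ky Fan's minimum principle.

Suppose now that $\mu_k<\mu_{k+1}$, and let $P_k(\om)$ project onto the first $k$ eigenvectors of $\bar A_\om$. Its range is material, and has energy $\bar\mu_k$ by \eqref{eq:trace}. Birkhoff's theorem gives $\tr(A_{\om,T}P_k(\om))\to\bar\mu_k$, so that
$$
\limsup_{T\to\infty}\sum_{j\le k}\mu_j(\om,T)\le\bar\mu_k .
$$
On the other hand, \eqref{eq:AR} gives $\liminf_T\mu_j(\om,T)\ge\mu_j$ for every $j$. Hence $\mu_j(\om,T)\to\mu_j$ for $j\le k$. Every $j$ with $\mu_j<\infty$ is covered by some such $k$, and when $\mu_j=\infty$ the lower limit suffices. Also, $\mu_1=0$ and $\mu_2\ge\nu_2$, since $U_\om^{(t)}$ preserves constants and means.

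We next record a stability estimate. Choose $\gamma>0$ with $\mu_{k+1}^R-\mu_k^R\ge\gamma$ for all large $R$, and let $P^R$ project onto the first $k$ eigenvectors of $\bar A^R_\om$. Every orthogonal projection $P$ of rank $k$ satisfies
$$
\tr(\bar A_\om^RP)-\bar\mu_k^R\ge\gamma\big(k-\tr(PP^R)\big)=\tfrac\gamma2\|P-P^R\|_\HS^2 .
$$
We apply this both to $P$ and to $P_k(\om)$, for which $\tr(\bar A^R_\om P_k(\om))\le\bar\mu_k$. For large $R$, this gives
\begin{equation}\label{eq:stab}
\tfrac\gamma4\|P-P_k(\om)\|_\HS^2\le\tr(\bar A_\om^RP)-\bar\mu_k+2(\bar\mu_k-\bar\mu_k^R).
\end{equation}
If $P=P_T$ projects onto the first $k$ eigenfunctions of $A_{\om,T}$, then $\limsup_T\tr(\bar A^R_\om P_T)\le\bar\mu_k$ by \eqref{eq:AR}. Letting $R\to\infty$ in \eqref{eq:stab} shows that $P_T\to P_k(\om)$. This proves Proposition~\ref{prop:dynlap}.

\subsection{Estimation of the exponents from below}\label{s:below}
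We prove \eqref{eq:lower}, assuming as we may that $\bar\mu_k<\infty$. Fix $\om$ and $T$. Let $\Theta$ be the exterior product of the first $k$ eigenfunctions of $A_{\om,T}$, and let $\Theta^0(t)=\bigwedge^kU_\om^{(t)}\Theta$. Then
$$
\int_0^T\|\nabla\Theta^0\|^2dt=Ta_T,\qquad a_T:=\sum_{j\le k}\mu_j(\om,T).
$$
Subtracting the equations for $\Theta^\ka$ and $\Theta^0$ gives
$$
\tfrac12\tfrac d{dt}\|\Theta^\ka-\Theta^0\|^2=-\ka\langle\nabla\Theta^\ka,\nabla\Theta^\ka-\nabla\Theta^0\rangle .
$$
The difference vanishes at $t=0$, so
$$
\int_0^T\|\nabla\Theta^\ka\|^2dt\le\int_0^T\langle\nabla\Theta^\ka,\nabla\Theta^0\rangle\,dt .
$$
By Cauchy--Schwarz, the left side is at most $Ta_T$. Now \eqref{eq:energy} gives
$$
\|\Theta^\ka(T)\|^2\ge1-2\ka Ta_T .
$$
This bound is informative only for $\ka Ta_T<\frac12$, but it controls the limit $\ka\to0$. Lemma~\ref{lem:half}(a) applies with $y=0$ and $a=Ta_T$, and yields
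\begin{equation}\label{eq:finiteT}
\Big|\Big\{\ka>0:-\tfrac1T\log\big\|{\textstyle\bigwedge^k}\LL_\om^{\ka(T)}\big\|>s\ka a_T\Big\}\Big|_{\log}\le m(s).
\end{equation}

By Fubini's theorem, we may choose $\om$ such that $a_T\to\bar\mu_k$ and such that the limit \eqref{eq:kingman} holds, along integer $T$, for almost every $\ka$. Then almost every $\ka$ with $\Lambda_k^\ka>s\ka\bar\mu_k$ belongs to the set in \eqref{eq:finiteT} for all large integers $T$. Fatou's lemma gives \eqref{eq:lower}.

\subsection{Estimation of the exponents from above}

\begin{lem}\label{lem:gamma}
For fixed $k$, $R$ and $T$, there is an almost surely finite measurable function $C(\om)$ with the following property. For all $\ka\in(0,1]$ and every $k$-dimensional subspace $V$, with orthogonal projection $P$,
$$
-\frac1{\ka T}\log\vol(\LL_\om^{\ka(T)}|V)\ge\tr(A^R_{\om,T}P)-C(\om)\sqrt\ka .
$$
\end{lem}

\begin{proof}
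Denote the left side by $D$. We may assume that $D\le kR$. Below, $C$ depends only on $k$, $R$, $T$ and the Lipschitz constants of $(\Phi_\om^t)^{\pm1}$ for $0\le t\le T$.

Let $\Theta$ be a unit $k$-vector representing $V$. Since $\|\Theta^\ka(t)\|\le1$, \eqref{eq:energy} gives
\begin{equ%
ation}\label{eq:D}
\int_0^T\|\nabla\Theta^\ka\|^2dt\le\int_0^T\frac{\|\nabla\Theta^\ka\|^2}{\|\Theta^\ka\|^2}\,dt=TD\le C .
\end{equation}
Write $\hat U_t=\bigwedge^kU_\om^{(t)}$ and $\eta(t)=\hat U_t^*\Theta^\ka(t)$. For $\zeta\in H^1(X^k)$ antisymmetric,
$$
\tfrac d{dt}\langle\eta,\zeta\rangle=-\ka\langle\nabla\Theta^\ka,\nabla\hat U_t\zeta\rangle,
$$
so that $|\langle\eta(t)-\Theta,\zeta\rangle|\le C\ka\|\nabla\zeta\|$. We also have $\|\nabla\eta\|\le C\|\nabla\Theta^\ka\|$ and $1-\|\eta\|^2\le C\ka$. Taking $\zeta=\eta(t)$, we get, for almost every $t$,
$$
\|\eta-\Theta\|^2=1-\|\eta\|^2+2\langle\eta-\Theta,\eta\rangle\le C\ka\big(1+\|\nabla\Theta^\ka\|\big).
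$$
Hence $\int_0^T\|\Theta^\ka(t)-\hat U_t\Theta\|^2dt\le C\ka$.

Let $\hat A^R$ be the sum of the operators $A^R$ acting on the $k$ variables separately. Then $0\le\hat A^R\le-\Delta$ and $\hat A^R\le kR$. By \eqref{eq:D},
$$
TD\ge\int_0^T\langle\hat A^R\Theta^\ka,\Theta^\ka\rangle\,dt\ge\int_0^T\langle\hat A^R\hat U_t\Theta,\hat U_t\Theta\rangle\,dt-C\sqrt\ka .
$$
The last integral equals $T\tr(A^R_{\om,T}P)$.
\end{proof}

By \eqref{eq:kingman}, Lemma~\ref{lem:gamma} and Fatou's lemma, $\liminf_{\ka\to0}\Lambda_k^\ka/\ka$ is at least the expected sum of the first $k$ min-max values of $A^R_{\om,T}$. Letting $T\to\infty$ and then $R\to\infty$ proves \eqref{eq:upper}.

We can now define $E$. For $k,j\ge1$, the set
$$
E_{k,j}=\{\ka:\Lambda_k^\ka>(1+1/j)\ka\bar\mu_k\}
$$
has finite logarithmic measure by \eqref{eq:lower}. Choose $\delta_{k,j}\in(0,1)$ such that $|E_{k,j}\cap(0,\delta_{k,j})|_{\log}<2^{-k-j}$, and let $E$ be the union of these intersections. Then $\Lambda_k^\ka/\ka\to\bar\mu_k$ for every $k$, as $\ka\to0$ outside $E$. If $\mu_k<\infty$, taking differences gives $\lam_k^\ka/\ka\to-\mu_k$. If $\mu_k=\infty$, the same follows from $-\lam_k^\ka\ge\Lambda_k^\ka/k$. This proves Theorem~\ref{mainthm}(a).

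\subsection{Convergence of the Oseledets spaces}\label{s:spaces}
Choose $\tau>0$ such that $\sigma^\tau$ is ergodic \cite{PS}. We use the semi-invertible multiplicative ergodic theorem \cite{GTQmet} for the strongly measurable cocycle of compact contractions $\LL_\om^{\ka(\tau)}$, in the following form. If $\lam_k^\ka>\lam_{k+1}^\ka$, there is a measurable equivariant splitting $V_k^\ka\oplus W_k^\ka$ with $\dim V_k^\ka=k$. Volumes in $V_k^\ka$ grow at rate $-\Lambda_k^\ka$, and vectors in $W_k^\ka$ grow at rate at most $\lam_{k+1}^\ka$. Moreover, $(W_k^\ka)^\perp$ is the corresponding $k$-dimensional space of the adjoint cocycle.

Let $\mu_k<\mu_{k+1}$, and let $\ka\to0$ outside $E$. By part (a), the splitting exists for small $\ka$. Let $P^\ka(\om)$ be the orthogonal projection onto $V_k^\ka(\om)$. Log-volume along an equivariant family is an additive cocycle, so for $T\in\tau\mathbb N$ Birkhoff's theorem gives
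$$
\EE\Big(-\frac1{\ka T}\log\vol\big(\LL_\om^{\ka(T)}|V_k^\ka(\om)\big)\Big)=\frac{\Lambda_k^\ka}\ka\to\bar\mu_k .
$$
In Lemma~\ref{lem:gamma}, the error may be replaced by $\min(kR,C(\om)\sqrt\ka)$, whose mean tends to zero. Hence
$$
\limsup_\ka\EE\tr(A^R_{\om,T}P^\ka(\om))\le\bar\mu_k .
$$
Letting $T\to\infty$, we see from \eqref{eq:AR} that the same holds with $\bar A^R_\om$ in place of $A^R_{\om,T}$. Now \eqref{eq:stab} gives
$$
\limsup_\ka\EE\|P^\ka(\om)-P_k(\om)\|_\HS^2\le\tfrac8\gamma(\bar\mu_k-\bar\mu_k^R),
$$
and the right side tends to zero as $R\to\infty$.

The adjoint cocycle is the transfer operator cocycle of the field $-u$, driven by $\sigma^{-t}$. It has the same Lyapunov exponents. It also has the same operators $\bar A^R_\om$, since forward and backward ergodic averages agree. The preceding argument therefore shows that $(W_k^\ka(\om))^\perp$ also converges in probability to the range of $P_k(\om)$. Thus the range and the kernel of $\Pi_k^\ka(\om)$ converge to those of $P_k(\om)$, which proves (b). The proof of Theorem~\ref{mainthm} is complete.

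\section{Lower bounds without coherent structures}
In this section we apply Lemma~\ref{lem:half} from the other end of the real axis. At large diffusivity every flow is a small perturbation of rest, and the lemma carries this information to small diffusivities.

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
The inequality $\Lambda_k^\ka\ge\ka\bar\nu_k$ follows from \eqref{eq:energy}. Let $\Theta=\varphi_1\wedge\dots\wedge\varphi_k$, and let $\tilde A=-\Delta-\bar\nu_k$ on antisymmetric functions. Since $\nu_k<\nu_{k+1}$, the kernel of $\tilde A$ is spanned by $\Theta$.

The vector $B\Theta$ is orthogonal to $\Theta$. It is a combination of the eigenvectors of $\tilde A$ obtained by replacing one factor $\varphi_i$ by some $\varphi_j$ with $j>k$. Therefore $\|\tilde A^{-1/2}B\Theta\|^2=\beta(\sigma^t\om)$, where
$$
\beta(\om)=\sum_{i\le k<j}\frac{\langle u_\om\cdot\nabla\varphi_i,\varphi_j\rangle^2}{\nu_j-\nu_i}\le C_k\|u_\om\|^2,\qquad
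C_k=\frac{\sum_{i\le k}\|\nabla\varphi_i\|_\infty^2}{\nu_{k+1}-\nu_k}.
$$

Let $\psi(t)=e^{\ka\bar\nu_kt}\Theta^\ka(t)$, so that $\partial_t\psi+B\psi=-\ka\tilde A\psi$. Write $\psi=\alpha\Theta+\eta$ with $\eta\perp\Theta$. Then $|\alpha|\le1$, $\eta(0)=0$, and
$$
\tfrac12\tfrac d{dt}\|\eta\|^2=-\alpha\langle B\Theta,\eta\rangle-\ka\|\tilde A^{1/2}\eta\|^2
\le\sqrt\beta\,\|\tilde A^{1/2}\eta\|-\ka\|\tilde A^{1/2}\eta\|^2 .
$$
Put $b_T=\frac1T\int_0^T\beta(\sigma^t\om)\,dt$. Integrating and using Cauchy--Schwarz, we obtain $\int_0^T\|\tilde A^{1/2}\eta\|^2dt\le Tb_T/\ka^2$. Hence
$$
\|\psi(T)\|^2=1-2\ka\int_0^T\|\tilde A^{1/2}\eta\|^2dt\ge1-2Tb_T/\ka .
$$
Lemma~\ref{lem:half}(b), with $y=\infty$ and $F(z)=e^{z\bar\nu_kT}\Theta^z(T)$, now gives
$$
\Big|\Big\{\ka>0:-\tfrac1T\log\big\|{\textstyle\bigwedge^k}\LL_\om^{\ka(T)}\big\|>\ka\bar\nu_k+sb_T/\ka\Big\}\Big|_{\log}\le m(s).
$$
Almost surely, $b_T\to\EE\beta\le C_k\mathcal K$. The first claim follows from Fubini's theorem and Fatou's lemma, as in \S\ref{s:below}.

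Since $m(s)\to0$ as $s\to\infty$, and there are infinitely many $k$ with $\nu_k<\nu_{k+1}$, all exponents are finite for almost every $\ka$. Finally, take the least $k\ge2$ with $\nu_k<\nu_{k+1}$. Then $\bar\nu_k=(k-1)\nu_2$ and $-(k-1)\lam_2^\ka\le\Lambda_k^\ka$, while $-\lam_2^\ka=\Lambda_2^\ka\ge\ka\nu_2$. This gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:individual}]
We first treat one large diffusivity by the classical cone argument. Split $\theta=\theta^-+\theta^+$, where $\theta^-$ is the projection onto $\varphi_1,\dots,\varphi_k$, and put $p=\|\theta^-\|$ and $q=\|\theta^+\|$. Choose $k$ such that $\nu_k<\nu_{k+1}$ and $p^2-q^2\ge\frac12$ at time zero. Set
$$
b=\|u\|_\infty\sqrt{\nu_k},\qquad y=\max\Big(1,\frac{2b}{\nu_{k+1}-\nu_k}\Big),\qquad\gamma=y\nu_k+b .
$$
At diffusivity $y$, the skew-symmetry of $u\cdot\nabla$ gives
\begin{align*}
\tfrac12\tfrac d{dt}(p^2-q^2)&=-y\|\nabla\theta^-\|^2+y\|\nabla\theta^+\|^2+2\langle\theta^+,u\cdot\nabla\theta^-\rangle\\
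&\ge-(y\nu_k+b)p^2+(y\nu_{k+1}-b)q^2\ge-\gamma(p^2-q^2).
\end{align*}
Thus $\|\theta^y(t)\|^2\ge\frac12e^{-2\gamma t}$. For $t\ge1$, it follows that $-\log\|\theta^y(t)\|\le Kt/y$, where $K=y(\gamma+1)$. Lemma~\ref{lem:half}(b), applied to $F(z)=\theta^z(t)$, gives \eqref{eq:individual}.

If $\frac1t\log\|\theta^\ka(t)\|\to-\infty$, then for every $s$, the diffusivity $\ka$ lies in the set in \eqref{eq:individual} for all large integers $t$. By Fatou's lemma, such $\ka$ form a null set.

For the last statement, take $t=2^j$ and $s=3\log j$. Since $\sum_{j\ge2}m(3\log j)<\infty$, the Borel--Cantelli lemma shows that, for almost every $\ka$,
$$
\|\theta^\ka(2^j)\|\ge\exp(-3K2^j\log j/\ka)
$$
for all large $j$. Intermediate times are covered because $\|\theta^\ka(t)\|$ is non-increasing.
\end{proof}

\section{Necessity of the exceptional set}
We now prove Theorem~\ref{thm:example}. The forcing will contain rare episodes which, at selected diffusivities, send the slowest mode exactly into the faster ones. This is the mechanism behind the discontinuities of Lyapunov exponents in \cite{Bochi,GTQcollapse}.

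\subsection{Reduction to one dimension}
Let $X=(\RR/4\pi\ZZ)\times(\RR/2\pi\ZZ)$ and $u=(2\dot c(t)\sin y,0)$, where $c$ is a stationary ergodic process. The function $\cos(x/2-c(t)\sin y)$ has mean zero and is transported by the flow. By Proposition~\ref{prop:dynlap},
$$
\mu_2\le\tfrac14+\tfrac12\EE c^2 .
$$
Each Fourier sector $e^{ijx/2}f(y)$ is invariant under \eqref{eq:AD}. Functions of mean zero in the sectors $j\ne\pm1$ decay at rate at least $\ka$. The sectors $j=\pm1$ are complex conjugates, and after removing the factor $e^{-\ka t/4}$, the equation for $j=1$ is
\begin{equation}\label{eq:1d}
\partial_tf=-i\dot c(t)\sin y\,f+\ka\,\partial_y^2f .
\end{equation}
If $\chi(\ka)$ is the top exponent of \eqref{eq:1d}, then $\lam_2^\ka\le\max(-\ka,\chi(\ka)-\ka/4)$. It therefore suffices to find $c$, a number $\delta\in(0,1)$ and a sequence $\ka_n\to0$ such that
\begin{equation}\label{eq:goal}
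\EE c^2<\delta,\qquad\chi(\ka_n)\le-\delta\ka_n/2 .
\end{equation}

\subsection{Words and episodes}
A \emph{word} $w$ of length $|w|=T$ is a smooth function $c\colon[0,T]\to[0,3]$ which vanishes near the endpoints. Let $G_w(\ka)$ be the corresponding solution operator of \eqref{eq:1d}, acting on $L^2$ of the circle with normalized measure. It is a contraction, it is norm-continuous in $\ka>0$, and it commutes with the conjugation $f(y)\mapsto\overline{f(-y)}$. Let $\Pi$ be the orthogonal projection onto the constants.

If $\ka T=r$ and the mean of $c^2$ over $w$ is at most $\ep$, then
\begin{equation}\label{eq:FK}
\|G_w(\ka)-\Pi\|\le e^{-r}+\sqrt{2r\ep}+r\sqrt\ep .
\end{equation}
To see this, let $Y_t=y+\sqrt{2\ka}\,W_t$, with $W$ a Brownian motion. The Feynman--Kac formula gives $G_wf(y)=\EE(e^{-iZ}f(Y_T))$, where
\begin{align*}
Z&=\int_0^T\dot c(T-t)\sin Y_t\,dt\\
&=\int_0^Tc(T-t)\big(\sqrt{2\ka}\cos Y_t\,dW_t-\ka\sin Y_t\,dt\big).
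\end{align*}
Thus $(\EE Z^2)^{1/2}\le\sqrt{2r\ep}+r\sqrt\ep$. By Cauchy--Schwarz, this bounds $\|G_w-e^{r\partial_y^2}\|$, and \eqref{eq:FK} follows.

The \emph{episode} $e_\ell$ is the following word. It rises from $0$ to $\frac32$, stays there for time $\ell$, rises to $3$, stays there for time $\ell$, and returns to $0$. The three transitions take unit time and do not depend on $\ell$. As $\ell\to\infty$ with $r>0$ fixed, $\langle G_{e_\ell}(r/\ell)1,1\rangle$ tends to
$$
b(r)=\big\langle e^{3i\sin y}\,e^{r\partial_y^2}\,e^{-\frac32i\sin y}\,e^{r\partial_y^2}\,e^{-\frac32i\sin y}\,1,\ 1\big\rangle .
$$
This is a real continuous function with $b(0)=1$. As $r\to\infty$, it tends to $J_0(3)J_0(\frac32)^2<0$, where $J_0$ is the Bessel function. Fix $0<r_-<r_+$ and $\rho\in(0,1)$ with $b(r_-)>2\rho$ and $b(r_+)<-2\rho$.

Choose $\eta>0$ so small that every contraction $P$ with $\|P-\Pi\|\le\eta$ has a spectral projection $\Pi_P$ of rank one, depending continuously on $P$, with
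$$
\|\Pi_P-\Pi\|\le\rho/4,\qquad\|P(1-\Pi_P)\|\le e^{-2}.
$$
Choose $r_0>1$ with $e^{-r_0}<\eta/2$, and put $r_1=2r_0r_+/r_-$ and $\delta=1/(2r_1)$. Finally, choose $\ep\in(0,\delta)$ with $\sqrt{2r_1\ep}+r_1\sqrt\ep<\eta/2$.

\subsection{Construction of the forcing}
Let $w_0$ be the zero word of length one. Suppose that $w_n$ has been constructed, and that the mean of $c^2$ over it is at most $\ep$. Take $\ell>(n+1)r_+$ so large that $\langle G_{e_\ell}(r_\pm/\ell)1,1\rangle$ are within $\rho$ of $b(r_\pm)$, and that some integer $j$ satisfies
$$
r_0\le j|w_n|r_-/\ell\le2r_0 .
$$
For $\ka\in[r_-/\ell,r_+/\ell]$, we have $r_0\le\ka j|w_n|\le r_1$. By \eqref{eq:FK}, the operator $P=G_{w_n}(\ka)^j$ is then within $\eta$ of $\Pi$.

The function $\ka\mapsto\tr(\Pi_PG_{e_\ell}(\ka))$ is continuous on this interval. It is real, because both operators commute with the conjugation. It differs from $\langle G_{e_\ell}(\ka)1,1\rangle$ by at most $\rho/2$, so it changes sign. Let $\ka_{n+1}$ be one of its zeros. At this diffusivity $\Pi_PG_{e_\ell}\Pi_P=0$, and consequently
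$$
\|P^NG_{e_\ell}P^N\|\le3e^{-2N}\qquad(N\ge1).
$$
Define $w_{n+1}$ as the concatenation $w_n^{jN}\,e_\ell\,w_n^{jN}$. We have $\ka_{n+1}|w_{n+1}|\le2Nr_1+\ka_{n+1}|e_\ell|$. For large $N$, therefore,
\begin{equation}\label{eq:word}
\|G_{w_{n+1}}(\ka_{n+1})\|\le\exp(-\delta\ka_{n+1}|w_{n+1}|).
\end{equation}
We also take $N$ so large that the new episode occupies a proportion less than $2^{-n-1}\ep/9$ of $w_{n+1}$. All episodes together then occupy a proportion less than $\ep/9$ of $w_{n+1}$. The mean of $c^2$ is at most $\ep$, and the induction continues.

These words define a rank-one flow by cutting and stacking, with the episodes as spacers. It has finite measure because the proportions are summable, and rank-one flows are ergodic. The resulting stationary process has bounded derivatives of all orders and satisfies $\EE c^2\le\ep<\delta$. For each $n$, copies of $w_n$ fill at least half of the time along almost every orbit. Between these copies the evolution is a contraction, so \eqref{eq:word} gives $\chi(\ka_n)\le-\delta\ka_n/2$. Since $\ka_n<1/n$, this establishes \eqref{eq:goal} and proves Theorem~\ref{thm:example}.

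\end{document}
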